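\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}^2}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\ep}{\epsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{defn}{Definition}
\newtheorem*{ass}{Assumption (A)}

\title[Quasilinear gPAM with measurable, degenerate diffusivity]{Quasilinear generalized parabolic Anderson model with measurable and degenerate diffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the renormalised $2$-dimensional equation
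$$\partial_tu-a(u)\Delta u=g(u)\xi,$$
driven by space white noise, is well-posed for all times and all bounded initial conditions, with no continuity or ellipticity assumption on $a$. Only the quotient $g/a$ has to be regular. In its divergence form, the result covers the two-phase Stefan problem and all porous medium equations, with a noise that need not vanish where the diffusion degenerates. The proof combines a flow transformation with a logarithmic stability estimate in $H^{-1}$.
\end{abstract}

\maketitle

\section{Introduction}

Regularity structures \cite{H} and paracontrolled calculus \cite{GIP} were designed for semilinear singular stochastic PDEs. They were extended to quasilinear equations by Otto and Weber \cite{OW}, Furlan and Gubinelli \cite{FG}, and Bailleul, Debussche and Hofmanov\'a \cite{BDH}. The last two works deal with
\begin{equation}\label{EqQ}
\partial_tu-a(u)\Delta u=g(u)\xi,
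\end{equation}
where $\xi$ is the zero mean space white noise on the torus $\TT$. Let $\xi^\ep:=P_\ep\xi$ be its regularisation by the heat semigroup, and set $c^\ep:=\EE|\nabla\Delta^{-1}\xi^\ep(0)|^2$. Theorem 1 of \cite{BDH} states that if $a,g\in C^3_b$, $\inf a>0$ and $u_0\in C^\alpha$ with $\frac23<\alpha<1$, then the solutions of
\begin{equation}\label{EqQeps}
\partial_tu^\ep-a(u^\ep)\Delta u^\ep=g(u^\ep)\xi^\ep-c^\ep\big(g\,(g/a)'\big)(u^\ep),\qquad u^\ep(0)=u_0,
\end{equation}
converge almost surely in the parabolic H\"older space $\mcC^\alpha$, on a short random time interval.

The quasilinear theory now covers much rougher noises \cite{GH,BM,BHK,OSSW}. These works expand the solution around frozen values of the diffusivity, which must therefore be positive and several times differentiable. Global existence is known for semilinear equations \cite{CFW,SZZ,ES,SS} and for some quasilinear equations in one space dimension \cite{FX,BGN}. The closest work on degenerate equations is that of Tempelmayr and Weber \cite{TW}, who allow time-dependent noises. They prove a priori bounds for singular porous medium equations with exponent $M<2$, when the noise coefficient vanishes to order $M+1$ at the degeneracy. Their bounds do not give uniqueness or convergence.

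We show here that for equation \eqref{EqQ} one can dispense with the regularity of $a$, with its ellipticity, with the regularity of $u_0$ and with the short time horizon. We use the divergence form pointed out in \cite{BDH}. Let $A$ be a primitive of $1/a$, and set $\rho^\ep:=A(u^\ep)$, $b:=A^{-1}$ and $f:=g/a$. Division by $a$ turns \eqref{EqQeps} into
\begin{equation}\label{EqEps}
\partial_t\rho^\ep-\Delta u^\ep=f(u^\ep)\xi^\ep-c^\ep(ff')(u^\ep),\qquad u^\ep=b(\rho^\ep),\qquad\rho^\ep(0)=\rho_0.
\end{equation}
This equation makes sense even when $b$ is not injective.

\begin{ass}
The function $b:\RR\to\RR$ is nondecreasing, onto and locally Lipschitz. The function $f$ is $C^2$, and $f'$, $f''$ and $ff''$ are bounded. For some constant $C$, we have $b'\,(1+|f\circ b|)\leq C(1+|b|)$ almost everywhere.
\end{ass}

\begin{thm}\label{ThmMain}
Almost surely, the following holds for all $(b,f)$ satisfying {\rm(A)}, all $\rho_0\in L^\infty(\TT)$ and all $0<s<T<\infty$.
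\begin{enumerate}
\item For $0<\ep\leq1$, equation \eqref{EqEps} has a unique bounded weak solution $\rho^\ep$ on $[0,T]$. As $\ep\downarrow0$, the $\rho^\ep$ converge in $C([0,T],H^{-1})$ to a function $\rho=\rho^0$, and the $u^\ep$ converge to $u=b(\rho)$ uniformly on $[s,T]\times\TT$. The limit is the unique energy solution of the singular equation
\begin{equation}\label{EqLimit}
\partial_t\rho-\Delta b(\rho)=f(b(\rho))\,\xi,\qquad\rho(0)=\rho_0.
\end{equation}
\item Let $0<\theta<1$ and $\ep,\bar\ep\in[0,1]$, and let $\bar\rho^{\,\bar\ep}$ start from $\bar\rho_0\in L^\infty$. If $\|\rho_0-\bar\rho_0\|_{H^{-1}}+\ep+\bar\ep\leq\delta\leq1$, then
\begin{equation}\label{EqStab}
\sup_{t\leq T}\big\|\rho^\ep(t)-\bar\rho^{\,\bar\ep}(t)\big\|_{H^{-1}}\leq K\exp\big(-|\log\delta|^\theta\big),
\end{equation}
where $K$ depends only on $\xi,b,f,T,\theta$ and a bound on $\|\rho_0\|_\infty+\|\bar\rho_0\|_\infty$.
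\item If $b'$ takes its values in a compact subinterval of $(0,\infty)$, then $u^\ep\to u$ in $\mcC^\alpha([s,T]\times\TT)$ for some $\alpha>0$. If $b'$ is also continuous, this holds for every $\alpha<1$.
\end{enumerate}
\end{thm}

Energy solutions are defined in Section \ref{SecSetting}. For equation \eqref{EqQ} the result reads as follows.

\begin{cor}\label{CorMain}
Let $a\geq0$ be a Borel function with $1/a\in L^1_{\rm loc}(\RR)$, and let $g=af$ with $f\in C^2$ and $f',f'',ff''$ bounded. Assume that $a$ and $g$ grow at most linearly. Almost surely, for every $u_0\in L^\infty$, the solutions of \eqref{EqQeps}, understood in the form \eqref{EqEps}, converge locally uniformly on $(0,\infty)\times\TT$. Under the hypotheses of \cite{BDH}, the limit extends the paracontrolled solution and the convergence holds in $\mcC^\alpha([0,T]\times\TT)$ for every $T$.
\end{cor}

Assumption (A) holds for every Lipschitz nondecreasing surjection $b$, with $f$ affine or in $C^2_b$. An example is the Stefan nonlinearity $b(\rho)=(\rho-1)_+-(-\rho)_+$, for which $f(u)\xi$ is a heat source depending on the temperature. It also holds for $b(\rho)=|\rho|^{M-1}\rho$, with any $M\geq1$ and $f\in C^2_b$. In neither case do we require $f(0)=0$.

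The Lipschitz condition on $b$ cannot be relaxed to a H\"older condition. Take $f(u)=u$ and $b(\rho)=|\rho|^{M-1}\rho$ with $0<M<1$. With positive probability, $\Delta+\xi^\ep-c^\ep$ has a positive top eigenvalue. The equation $(\Delta+\xi^\ep-c^\ep)U=U^{1/M}/(1-M)$ then has a positive solution, lying between a small multiple of the top eigenfunction and a large constant. Both $0$ and $t^{1/(1-M)}U^{1/M}$ solve \eqref{EqEps} with $\rho_0=0$. When $1/a$ is not locally integrable, weak solutions of \eqref{EqQ} may be non-unique even for $g=0$, see \cite{DL}.

Two restrictions remain. The counterterm contains $(g/a)'$, so this quotient needs some regularity, but we do not claim that $C^2$ is optimal. Also, our stability proof uses the exact logarithmic behaviour of white noise in dimension $2$, and does not apply to rougher noises.

\smallskip

The proof uses no Schauder estimate. We remove the frequencies of $\xi$ above $2^n$ with the flow of $f$, at the price of an error that is exponentially small in $n$. The main point is that the remaining frequencies amplify errors at a rate that is only linear in $n$, whatever the function $b$.

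The flow transformation is that of Doss and Sussmann \cite{D,S}. For $f(u)=u$ it is the exponential transformation of Hairer and Labb\'e \cite{HL}. A renormalised energy inequality related to Lemma \ref{LemCac} appears in \cite{TW}. We compare solutions with Oleinik's test function \cite[Chapter 5]{V} and conclude in the manner of Yudovich \cite{Y}. Logarithmic bounds for the truncated noise were used on other equations by Debussche and Weber \cite{DW} and by Hairer and Rosati \cite{HR}. Our continuity argument adapts deterministic ideas from \cite{CE,DV}.

Section \ref{SecSetting} introduces the notion of solution and proves Theorem \ref{ThmMain}: a priori bounds first, then stability, then the passage to the limit. Two side results are proved in the Appendix.

\medskip

\noindent\textbf{Notations.}
\begin{itemize}
\item We take $\TT=(\RR/2\pi\mathbb Z)^2$ and write $\|\cdot\|_q$ for the norm of $L^q(\TT)$. The brackets $\langle\cdot,\cdot\rangle$ and the sign $\int$ without a domain refer to $\TT$, while $\iint_I$ is the integral over $I\times\TT$. The spatial H\"older--Besov spaces are denoted by $C^\alpha$.
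\item For a compact interval $I$, the space $\mcH(I)$ consists of the bounded functions $\varphi$ on $I\times\TT$ with $\partial_t\varphi,\nabla\varphi\in L^2$. Its norm is the sum of the three corresponding norms.
\item $Q_r:=(t_0-r^2,t_0]\times B(x_0,r)$ is the parabolic cylinder with top $(t_0,x_0)$.
\item Constants in $\lesssim$ and $\simeq$ may depend on $b,f,T$, on the realisation of $\xi$, on fixed exponents and on a bound for $\|\rho_0\|_\infty$. They never depend on $\ep$ or on the truncation level $n$.
\end{itemize}

\section{Variational setting}\label{SecSetting}

For $j\geq0$, let $\xi_j$ be the part of the Fourier series of $\xi$ with frequencies $2^j\leq|k|<2^{j+1}$. These fields are independent. For $n\geq0$, set
$$X:=(-\Delta)^{-1}\xi,\qquad\xi_{<n}:=\sum_{j<n}\xi_j,\qquad X_{<n}:=(-\Delta)^{-1}\xi_{<n},\qquad Y_n:=X-X_{<n}.$$
A superscript $\ep\in[0,1]$ on one of these fields denotes the action of $P_\ep$. Put $c^\ep_n:=\EE|\nabla X^\ep_{<n}(0)|^2$ and $c_n:=c_n^0$. For $\ep>0$, define the centred fields
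$$\zeta^\ep_n:=|\nabla Y^\ep_n|^2-(c^\ep-c^\ep_n),\qquad\widehat\zeta^\ep_n:=\zeta^\ep_n+2Y^\ep_n\xi^\ep_{<n}.$$
The next two lemmas are proved in the Appendix. The first is our only probabilistic input.

\begin{lem}\label{LemNoise}
Almost surely,
\begin{equation}\label{EqSquare}
\sup_{x\in\TT}\,\sum_{j<n}4^{-j}\xi_j(x)^2\lesssim n\qquad(n\geq1).
\end{equation}
Moreover, for $0<\delta<\kappa<1$, the maps $\ep\mapsto\zeta^\ep_n,\widehat\zeta^\ep_n\in C^{-\kappa}$ extend continuously to $[0,1]$, and $\|\zeta^\ep_n\|_{C^{-\kappa}}+\|\widehat\zeta^\ep_n\|_{C^{-\kappa}}\lesssim2^{-\delta n}$.
\end{lem}

We fix such a realisation from now on. By \eqref{EqSquare} and Bernstein's inequalities, $Y^\ep_n$ is uniformly bounded, and continuous in $\ep$, in every $C^\alpha$ with $\alpha<1$. For $n\geq1$ we have
\begin{equation}\label{EqSizes}
\|Y^\ep_n\|_\infty\lesssim\sqrt n\,2^{-n},\qquad\|\nabla X^\ep_{<n}\|_\infty\lesssim n^{3/2},\qquad\|\xi^\ep_{<n}\|_\infty\lesssim\sqrt n\,2^n,\qquad c^\ep_n\lesssim n,
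\end{equation}
and, if $\ep\leq2^{-4n}$,
\begin{equation}\label{EqClose}
\|\xi^\ep_{<n}-\xi_{<n}\|_\infty+\|\nabla(X^\ep_{<n}-X_{<n})\|_\infty+|c^\ep_n-c_n|\lesssim\sqrt n\,2^{-n}.
\end{equation}

\begin{lem}\label{LemPair}
Let $Y=Y^\ep_n$, $F\in C^1(\RR^2)$, $v,\varphi\in H^1\cap L^\infty$, $0<r\leq1$ and $0<\kappa\leq\frac14$. Assume that $H(y,x):=F(y,v(x))\varphi(x)$ satisfies $|H|+|\partial_yH|+r|\nabla_xH|\leq\omega(x)$ for $|y|\leq\|Y\|_\infty$. Then
$$\|F(Y,v)\varphi\|_{B^{2\kappa}_{1,\infty}}\lesssim r^{-2\kappa}\|\omega\|_1,\qquad\big|\langle\zeta,F(Y,v)\varphi\rangle\big|\lesssim r^{-2\kappa}\|\zeta\|_{C^{-\kappa}}\|\omega\|_1\quad(\zeta\in C^{-\kappa}).$$
\end{lem}

We use this lemma with $r=1$ and $\kappa=\frac14$ unless otherwise stated. By interpolation, the pairing is continuous along sequences that converge in $L^1$ and are bounded in $B^{2\kappa}_{1,\infty}$.

\smallskip

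Let $\Phi$ be the flow of $f$, defined by $\partial_y\Phi(y,v)=f(\Phi(y,v))$ and $\Phi(0,v)=v$. Set
$$p:=\partial_v\Phi=\exp\int_0^yf'(\Phi(y',v))\,dy',\qquad q:=p\,\partial_vp,\qquad\gamma:=p\cdot(ff')\circ\Phi.$$
The functions $p$ and $\gamma$ are $C^1$, and $|p-1|+|q|\lesssim|y|$ on bounded sets. Given $\ep\in[0,1]$, we consider unknowns and test functions of the form
$$u=\Phi(X^\ep,v),\qquad\psi=p(X^\ep,v)\,\varphi,\qquad v,\varphi\in H^1\cap L^\infty.$$
By the flow property they can be written, for every $n\geq0$, as
$$u=\Phi(Y^\ep_n,v_n),\quad\psi=p(Y^\ep_n,v_n)\,\varphi_n,\quad\text{where}\quad v_n:=\Phi(X^\ep_{<n},v),\quad\varphi_n:=p(X^\ep_{<n},v)\,\varphi.$$
The map $\varphi\mapsto\varphi_n$ is a bijection of $H^1\cap L^\infty$.

\begin{lem}\label{LemForm}
With $p,q,\gamma$ evaluated at $(Y^\ep_n,v_n)$, the quantity
\begin{equation}\label{EqForm}
\begin{split}
\mcE^\ep(u,\psi):={}&\int\big(p^2\nabla v_n\cdot\nabla\varphi_n+q|\nabla v_n|^2\varphi_n\big)-\langle\zeta^\ep_n,\gamma\varphi_n\rangle\\
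&-\int\big(f(u)\xi^\ep_{<n}-c^\ep_n(ff')(u)\big)\psi
\end{split}
\end{equation}
does not depend on $n\geq0$. For $\ep>0$ it equals $\int\nabla u\cdot\nabla\psi-\int\big(f(u)\xi^\ep-c^\ep(ff')(u)\big)\psi$.
\end{lem}

\begin{proof}
Let $\ep>0$ and $Y=Y^\ep_n$. We have
$$\nabla u=f(u)\nabla Y+p\nabla v_n,\qquad\nabla\psi=f'(u)\psi\nabla Y+\partial_vp\,\varphi_n\nabla v_n+p\nabla\varphi_n.$$
An integration by parts therefore gives
\begin{align*}
\int\big(\nabla u\cdot\nabla\psi+f(u)\psi\,\Delta Y\big)&=\int\big(p\nabla v_n\cdot\nabla\psi-f'(u)\psi\,\nabla Y\cdot\nabla u\big)\\
&=\int\big(p^2\nabla v_n\cdot\nabla\varphi_n+q|\nabla v_n|^2\varphi_n-\gamma|\nabla Y|^2\varphi_n\big).
\end{align*}
Since $-\Delta Y=\xi^\ep-\xi^\ep_{<n}$ and $\gamma\varphi_n=(ff')(u)\psi$, the lemma follows for $\ep>0$. For fixed $v,\varphi$ and $n$, the right hand side of \eqref{EqForm} is continuous at $\ep=0$ by Lemmas \ref{LemNoise} and \ref{LemPair}. This settles the case $\ep=0$.
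\end{proof}

\begin{defn}
An \textbf{energy solution} with parameter $\ep\in[0,1]$ is a bounded function $\rho\in C([0,T],H^{-1})$ such that $u:=b(\rho)$ and $v:=\Phi(-X^\ep,u)$ have the following properties.
\begin{itemize}
\item For every $I=[s,t]\subset(0,T]$ we have $v\in\mcH(I)$, and
$$[u]^2:=\sup_{x\in\TT,\,r>0}\ r^{-2}\int_0^{r^2\wedge T}\!\!\int_{B(x,r)}\tau\,|\partial_tu(\tau)|^2\,d\tau<\infty.$$
\item For every such $I$, every $\varphi\in\mcH(I)$ and $\psi=p(X^\ep,v)\varphi$,
\begin{equation}\label{EqWeak}
\big[\langle\rho,\psi\rangle\big]_s^t-\iint_I\rho\,\partial_t\psi+\int_I\mcE^\ep(u,\psi)=0.
\end{equation}
\end{itemize}
Its \textbf{size} is $\sup|\rho|+[u]$. An energy solution of \eqref{EqLimit} is one with $\ep=0$ and $\rho(0)=\rho_0$.
\end{defn}

The condition on $[u]$ is the Carleson estimate satisfied by the heat flow of a bounded function. We use it through its consequence
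\begin{equation}\label{EqCarl}
\int_s^{r^2\wedge T}\|\partial_tu\|_{L^2(B(x,r))}\leq[u]\,r\sqrt{\log(r^2/s)}\qquad(0<s<r^2\wedge T).
\end{equation}

We also need a chain rule. Let $\beta$ be a nondecreasing right inverse of $b$; it is locally bounded. For a function $F(x,u)$ with $F$ and $\partial_uF$ continuous, put $G(x,u):=\int_0^u\beta(u')\,\partial_uF(x,u')\,du'$. Outside a countable set of values of $u$, the function $\beta$ is continuous and $\rho=\beta(u)$. Where $u$ belongs to this countable set, $\partial_tu=0$ almost everywhere. Hence $\rho\,\partial_t[F(x,u)]=\partial_t[G(x,u)]$, and for $\varphi\in\mcH(I)$,
\begin{equation}\label{EqChain}
\big[\langle\rho,F\varphi\rangle\big]_s^t-\iint_I\rho\,\partial_t(F\varphi)=\big[\langle\rho F-G,\varphi\rangle\big]_s^t-\iint_I(\rho F-G)\,\partial_t\varphi.
\end{equation}

\subsection{A priori bounds}

\begin{lem}\label{LemCac}
For an energy solution, $I\subset(0,T]$ and $\varphi\in\mcH(I)$, we have
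$$\iint_I|\nabla v|^2\varphi^2\lesssim\sup_I\|\varphi\|_2^2+\iint_I\big(|\varphi\,\partial_t\varphi|+\varphi^2+|\nabla\varphi|^2\big).$$
The constant depends on the solution only through $\sup|\rho|$. In particular, $\iint_{[0,T]}|\nabla v|^2\lesssim1$.
\end{lem}

\begin{proof}
Take $\psi=p\,e^{Lv}\varphi^2$ in \eqref{EqWeak}, with $L$ so large that $Lp^2+q\geq1$. By \eqref{EqChain}, the first two terms of \eqref{EqWeak} are bounded by $C\sup_I\|\varphi\|_2^2+C\iint_I|\varphi\,\partial_t\varphi|$. Formula \eqref{EqForm} with $n=0$ and Lemma \ref{LemPair} give
$$\mcE^\ep(u,\psi)\geq\int e^{Lv}|\nabla v|^2\varphi^2-C\int(1+|\nabla v|)\big(\varphi^2+|\varphi\nabla\varphi|\big).$$
Young's inequality concludes the proof.
\end{proof}

\begin{prop}\label{PropApriori}
For $0<\ep\leq1$, equation \eqref{EqEps} has a unique bounded weak solution. It is an energy solution of size $\lesssim1$. For each $s>0$, the $u^\ep$ are equicontinuous on $[s,T]\times\TT$. Under the assumptions of Theorem \ref{ThmMain}(3), they are bounded in $\mcC^\alpha([s,T]\times\TT)$ for the exponents stated there.
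\end{prop}

\begin{proof}
Let $z$ and $w$ be the differences of the functions $\rho$ and $u$ for two bounded solutions, and let $W:=\int_0^tw$. Then $z=\Delta W+\int_0^tO(|w|)$. We multiply by $w=\partial_tW$ and use $zw\geq cw^2$ to get $\iint_{[0,t]}w^2\leq C_\ep t\iint_{[0,t]}w^2$. So $w$ and $z$ vanish for a short time, and uniqueness follows by iteration.

For the other claims, mollify $b,f,\rho_0$ and add a small multiple of the identity to $b$. Modify the coefficients outside a large interval, so that $b'$ is bounded and $f$ has compact support. The resulting uniformly parabolic equations have global smooth solutions \cite[Chapter V]{LSU}. On the chosen interval, fine enough approximations satisfy (A) with constants that depend neither on the approximation nor on the interval. Step 1 only evaluates the coefficients on an interval determined by these constants and the data, so we may assume that it never meets the modification.

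Steps 1 to 4 concern these smooth solutions, and the bounds are uniform in the approximation. Write $a:=b'\circ b^{-1}$ and $\zeta:=\zeta^\ep_0$. By Lemma \ref{LemForm},
\begin{equation}\label{EqV}
\int\Big(\frac{p^2}{a(u)}\,\partial_tv\,\varphi+p^2\nabla v\cdot\nabla\varphi+q|\nabla v|^2\varphi\Big)=\langle\zeta,\gamma\varphi\rangle.
\end{equation}
We use twice the fact that a nonnegative sequence with $x_{i+1}\leq CK^ix_i^2$ and $K>1$ tends to $0$ if $x_0\leq1/(CK)$.

\smallskip
\emph{Step 1: uniform bound.} Fix $m\geq1\vee\max v(0)$, and set
$$\ell=\ell(m):=\frac{1+|f(m)|}{2+2\|f'\|_\infty}\lesssim m,\qquad\Lambda:=\frac m\ell.$$
For $v\in[m,m+\ell]$ and $|y|\leq\|X\|_\infty$, we have $1+|f(\Phi(y,v))|\simeq\ell$. On this set, (A) gives
$$p\simeq1,\qquad|q|\lesssim1/\ell,\qquad|\gamma|+|\partial_y\gamma|\lesssim\ell,\qquad|\partial_v\gamma|\lesssim1,\qquad a\circ\Phi\lesssim\Lambda.$$
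Suppose that $\max v$ first reaches $m$ at time $t_1$ and $m+\ell$ at time $t_2$. We claim that $I:=[t_1,t_2]$ satisfies $\Lambda|I|\gtrsim1$. We may assume that $\Lambda|I|\leq1$.

For $k\in[m,m+\ell]$, test \eqref{EqV} with $\Theta(v):=\ell\big(e^{L(v-k)_+/\ell}-1\big)$. For a large constant $L$, we have $p^2\Theta'+q\Theta\gtrsim1$ on $\{v>k\}$. The first integrand is the time derivative of
$$J:=\int_k^v\Big(\frac{p^2}{a\circ\Phi}\Big)(X^\ep,v')\,\Theta(v')\,dv'\gtrsim\Lambda^{-1}(v-k)_+^2,$$
which vanishes at time $t_1$. By Lemma \ref{LemPair}, the right hand side is at most $C\int_{\{v>k\}}(\ell^2+\ell|\nabla v|)$. If $N(k)$ is the measure of $\{v>k\}$ in $I\times\TT$, we obtain
$$\Lambda^{-1}\sup_I\|(v-k)_+\|_2^2+\iint_I|\nabla(v-k)_+|^2\lesssim\ell^2N(k).$$
Ladyzhenskaya's inequality $\|h\|_4^4\lesssim\|h\|_2^2\|h\|_{H^1}^2$ now yields $\iint_I(v-k)_+^4\lesssim\Lambda\ell^4N(k)^2$. Thus $x_i:=\Lambda N\big(m+\frac\ell2(1-2^{-i})\big)$ satisfies $x_{i+1}\lesssim16^ix_i^2$ and $x_0\lesssim\Lambda|I|$. If $\Lambda|I|$ were small, we would get $v\leq m+\ell/2$ on $I$, which is false. This proves the claim.

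Define $m_0:=1\vee\max v(0)$ and $m_{i+1}:=m_i+\ell(m_i)\lesssim m_i$. These levels tend to infinity. Passing from $m_i$ to $m_{i+1}$ takes a time $\gtrsim\ell(m_i)/m_i\geq\log(m_{i+1}/m_i)$. Hence $v\lesssim m_0e^{CT}$. The lower bound is symmetric. So $u$ is bounded, and so is $\rho$ because $b$ is onto.

\smallskip
\emph{Step 2: time derivative.} Let $r\leq1$ and $Q_{2r}\subset(0,T]\times\TT$. Let $\chi$ be a standard cut-off function, equal to $1$ on $Q_r$ and vanishing near the parabolic boundary of $Q_{2r}$. For $\varphi=\chi^2\partial_tv$, equation \eqref{EqV} reads
$$\int\Big(\chi^2\frac{|\partial_tu|^2}{a(u)}+\frac{\chi^2}2\partial_t\big(p^2|\nabla v|^2\big)+2p\chi\,\partial_tu\,\nabla v\cdot\nabla\chi\Big)=\frac12\big\langle\zeta,\chi^2\partial_t[f(u)^2]\big\rangle.$$
Integrate by parts in time. By Lemma \ref{LemPair} at scale $r$, the right hand side contributes at most a constant times
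$$r^{-2\kappa}\int_{B(x_0,2r)}\big(1+r\chi^2|\nabla v|\big)(t_0)+r^{-2-2\kappa}\iint_{Q_{2r}}\big(1+r|\nabla v|\big).$$
Since $a(u)\lesssim1$, Young's inequality gives, for each $0<\kappa\leq\frac14$,
\begin{equation}\label{EqEnergy}
\iint_{Q_r}|\partial_tu|^2+\int_{B(x_0,r)}|\nabla v(t_0)|^2\lesssim r^{-2}\iint_{Q_{2r}}\big(|\nabla v|^2+r^{-2\kappa}\big).
\end{equation}
For $R\leq1$, cover $(0,R^2\wedge T]\times B(x,R)$ by cylinders $Q_r$ with tops in this set and $r=\sqrt{t_0}/4$, so that the $Q_{2r}$ have bounded overlap. Summing \eqref{EqEnergy} with weights $r^2$ gives
$$\int_0^{R^2\wedge T}\!\!\int_{B(x,R)}\tau|\partial_tu|^2\,d\tau\lesssim\int_0^{R^2\wedge T}\!\!\int_{B(x,2R)}\big(|\nabla v|^2+\tau^{-\kappa}\big)\,d\tau\lesssim R^2.$$
The last bound is Lemma \ref{LemCac} for a time-independent cut-off function. Radii $R>1$ are handled by a finite covering. Hence $[u]\lesssim1$.

\smallskip
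\emph{Step 3: equicontinuity.} Let $m$ lie in the range of $v$, and let $k\geq m$. Test \eqref{EqV} with $\Theta(v)\chi^2$, where now $\ell=1$ and $\chi$ is a parabolic cut-off function. We have $(v-k)_+^2\lesssim J\lesssim\mathbf 1_{v>k}$, because $p/(a\circ\Phi)=\partial_v(b^{-1}\circ\Phi)$. As in Step 1,
$$\iint\chi^4(v-k)_+^4\lesssim\Big(\big(1+\sup|\partial_t\chi|+\sup|\nabla\chi|^2\big)\,\big|\{v>k\}\cap\operatorname{supp}\chi\big|\Big)^2.$$
Use the levels $k_i=m+\delta(1-2^{-i-1})$ and the cylinders $Q^i=Q_{r(1+2^{-i})/2}$. Then $x_i:=r^{-4}|\{v>k_i\}\cap Q^i|$ satisfies $x_{i+1}\lesssim\delta^{-4}256^ix_i^2$ and $x_0\lesssim\delta^{-2}\fint_{Q_r}|v-m|^2$. Together with the symmetric bound, this gives
\begin{equation}\label{EqDG}
\sup_{Q_{r/2}}|v-m|\lesssim\Big(\fint_{Q_r}|v-m|^2\Big)^{1/6}.
\end{equation}
Now let $t_0\geq s$ and $0<\eta<\frac12$. Put $r_i:=\eta^i\min(1,\sqrt s/2)$ and $\Omega_i:=B(x_0,r_i)\setminus B(x_0,r_{i+1})$. By \eqref{EqEnergy},
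$$\sum_{i\geq0}\Big(\int_{\Omega_i}|\nabla v(t_0)|^2+\int_{s/2}^T\int_{\Omega_i}|\partial_tv|^2\Big)\leq C_s.$$
Given $i_*\geq1$, some term with $i<i_*$ is at most $C_s/i_*$. Let $m$ be the mean of $v(t_0)$ on that annulus. Poincar\'e's inequality on $\Omega_i$, integration in time, and the bound of Step 1 on the inner disc give
$$\fint_{Q_{r_i}}|v-m|^2\leq C\eta^2+C_{s,\eta}/i_*.$$
Choose $\eta$ small and then $i_*$ large. By \eqref{EqDG}, the oscillation of $v$ on $Q_{r_{i_*}}$ is as small as we wish, uniformly in $(t_0,x_0)$. So $v$ and $u$ are equicontinuous on $[s,T]\times\TT$.

\smallskip
\emph{Step 4: H\"older bounds.} Assume that $b'$ takes its values in a compact subinterval of $(0,\infty)$. The De Giorgi--Nash theorem \cite[Chapter III]{LSU} provides $\alpha_0\in(0,1)$ with the following property. If $\tilde a$ is measurable with values in this interval, then weak solutions of $\partial_th=\operatorname{div}(\tilde a\nabla h)$ in $Q_{1/4}$ satisfy
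$$\operatorname{osc}_{Q_\vartheta}h\leq C\vartheta^{\alpha_0}\|h\|_{L^2(Q_{1/4})}\qquad(\vartheta\leq1/8).$$
For constant $\tilde a$ this holds with exponent $1$. We set $\alpha_0=1$ if $b'$ is continuous.

Fix $0<\alpha<\alpha_0$, and let $E(r)$ be the standard deviation of $v$ on $Q_r$, where $t_0\geq s$. We claim that for a small fixed $\vartheta$ and all $r$ below a uniform threshold,
\begin{equation}\label{EqDecay}
E(r)\geq r^\alpha\quad\Longrightarrow\quad E(\vartheta r)\leq\vartheta^\alpha E(r).
\end{equation}
Since $E(\vartheta r)\leq\vartheta^{-2}E(r)$ in any case, this implies $E(r)\leq C_sr^\alpha$. Campanato's criterion then bounds $v$, and hence $u$, in $\mcC^\alpha$.

Suppose that \eqref{EqDecay} fails along a sequence of solutions and cylinders with $r\to0$. Write $E=E(r)$, and let $m$ be the mean of $v$ on $Q_r$. By Step 3, along a subsequence, $v-m\to0$ and $p\to p_*>0$ uniformly on $Q_r$, for a constant $p_*$. Test \eqref{EqV} with $(v-m)\chi^2$. The first integrand is $\chi^2\partial_tJ$ with $J\simeq(v-m)^2$, and the term containing $q$ is absorbed. Using then \eqref{EqEnergy} with $\kappa\leq1-\alpha$, we find
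$$\fint_{Q_{r/2}}|\nabla v|^2\lesssim E^2r^{-2},\qquad\fint_{Q_{r/4}}|\partial_tv|^2\lesssim E^2r^{-4}.$$
Let $u_*:=\Phi(X^\ep(x_0),m)$, and rescale the functions $(v-m)/E$, $(u-u_*)/E$ and $(\rho-b^{-1}(u_*))/E$ to $Q_1$. The oscillation of $X^\ep$ on $B(x_0,r)$ is $o(E)$. By Rellich's theorem, these functions converge in $L^2(Q_{1/4})$ along a subsequence to $\tilde v$, $p_*\tilde v$ and $\tilde\rho$. Here $p_*\tilde v=\tilde b(\tilde\rho)$, where $\tilde b$ is a limit of rescalings of $b$. It obeys the same derivative bounds, and it is linear if $b'$ is continuous.

In the rescaled equation \eqref{EqV} with a fixed smooth test function, the term containing $q$ is $O(E)$ and the right hand side is $O(r/E)$. Both tend to $0$, so $\partial_t\tilde\rho=\Delta\tilde b(\tilde\rho)$. Hence $\operatorname{osc}_{Q_\vartheta}\tilde v\leq C_1\vartheta^{\alpha_0}$, with $C_1$ depending only on the bounds for $b'$. This is a contradiction if $\vartheta$ was chosen with $C_1\vartheta^{\alpha_0}<\vartheta^\alpha$.

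\smallskip
\emph{Step 5: removal of the approximation.} For fixed $\ep$, the derivatives $\partial_t\rho$ are bounded in $L^2([0,T],H^{-1})$. Along a subsequence, the $\rho$ converge in $C([0,T],H^{-1})$, and the $u$ converge locally uniformly for positive times. For $\sigma\in\RR$, the inequality $(\rho-\sigma)(u-b(\sigma))\geq0$ passes to the limit, and this forces $u=b(\rho)$. The limit solves \eqref{EqEps} and inherits all the bounds above. It satisfies \eqref{EqWeak} by Lemma \ref{LemForm}.
\end{proof}

\subsection{Stability}

In this subsection $\rho$ and $\bar\rho$ are two energy solutions, with parameters $\ep,\bar\ep\in[0,1]$. Constants may also depend on a bound for their sizes. In the next four lemmas, $n\geq1$ is an integer such that $\ep,\bar\ep\leq2^{-4n}$. By \eqref{EqSizes}, \eqref{EqClose} and Lemma \ref{LemCac},
\begin{equation}\label{EqVn}
\begin{gathered}
|v_n-u|\lesssim\sqrt n\,2^{-n},\qquad|\partial_tv_n|\lesssim|\partial_tu|,\\
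|\nabla v_n|\lesssim1+|\nabla v|+|\nabla X_{<n}|,\qquad\iint_{[0,T]}|\nabla v_n|^2\lesssim n^3.
\end{gathered}
\end{equation}
We first show that $(\rho,v_n)$ almost solves the equation driven by $\xi_{<n}$.

\begin{lem}\label{LemTrunc}
For $I=[s,t]\subset(0,T]$ and $\varphi\in\mcH(I)$,
\begin{multline*}
\big[\langle\rho,\varphi\rangle\big]_s^t+\iint_I\big(\nabla v_n\cdot\nabla\varphi-\rho\,\partial_t\varphi\big)\\
=\iint_I\big(f(v_n)\xi_{<n}-c_n(ff')(v_n)\big)\varphi+O\big(2^{-n/5}\|\varphi\|_{\mcH(I)}\big).
\end{multline*}
\end{lem}

\begin{proof}
Assume that $\|\varphi\|_{\mcH(I)}=1$ and write $Y=Y^\ep_n$. Take $\psi=p(Y,v_n)\varphi$ in \eqref{EqWeak}, and use \eqref{EqForm} at level $n$.

In \eqref{EqChain} with $F=p(Y,v_n)$, we have $\rho F-G=\rho+O(\|Y\|_\infty)$. Replacing $p^2$ by $1$ and $q$ by $0$ costs $O(n^3\|Y\|_\infty)$. Since $\partial_y(p\,f\circ\Phi)=2\gamma$, we have
$$pf(u)=f(v_n)+2Y\gamma+O(Y^2),\qquad p\,(ff')(u)=(ff')(v_n)+O(|Y|).$$
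By \eqref{EqSizes}, these two remainders contribute $O(n^{3/2}2^{-n})$. By \eqref{EqClose}, so does the replacement of $\xi^\ep_{<n}$ and $c^\ep_n$ by $\xi_{<n}$ and $c_n$ in the leading terms. What is left is $\langle\widehat\zeta^\ep_n,\gamma\varphi\rangle$. Its time integral is $O(n^{3/2}2^{-2n/9})$, by Lemmas \ref{LemNoise} and \ref{LemPair}.
\end{proof}

Set $z:=\rho-\bar\rho$ and $w:=v_n-\bar v_n$. As $b$ is nondecreasing and locally Lipschitz,
\begin{equation}\label{EqMono}
zw\geq cw^2-C2^{-n/2}
\end{equation}
for some $c>0$. This is the only property of $b$ used below. Lemma \ref{LemTrunc} gives
\begin{equation}\label{EqDiff}
\big[\langle z,\varphi\rangle\big]_s^t+\iint_I\big(\nabla w\cdot\nabla\varphi-z\,\partial_t\varphi\big)=\iint_IVw\varphi+O\big(2^{-n/5}\|\varphi\|_{\mcH(I)}\big),
\end{equation}
where
$$V:=h\,\xi_{<n}-c_n\int_0^1(ff')'(\bar v_n+\sigma w)\,d\sigma,\qquad h:=\int_0^1f'(\bar v_n+\sigma w)\,d\sigma.$$
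The potential $V$ may be exponentially large in $n$. The following splitting shows that its effect is much smaller. Let $S_j:=\varpi(2^{-j}D)$, where $\varpi$ is smooth, radial, equal to $1$ on $B(0,\frac14)$ and supported in $B(0,\frac12)$.

\begin{lem}\label{LemSplit}
There are linear operators $T_1,T_2$ such that $\xi_{<n}H=T_1H+T_2H$ and
$$\|T_1H\|_2\lesssim\sqrt n\,\|\nabla H\|_2,\qquad\|T_2H\|_{H^{-1}}\lesssim\sqrt n\,\|S_nH\|_2.$$
Moreover, $\|\varphi\nabla X_{<n}\|_2^2\lesssim\|\nabla\varphi\|_2^2+n\|\varphi\|_2^2$ for $\varphi\in H^1$.
\end{lem}

\begin{proof}
Put $T_1H:=\sum_{j<n}\xi_j(H-S_jH)$ and $T_2H:=\sum_{j<n}\xi_jS_jH$. By Cauchy--Schwarz, \eqref{EqSquare} and Plancherel's identity,
$$\|T_1H\|_2^2\lesssim n\sum_j4^j\|H-S_jH\|_2^2\lesssim n\|\nabla H\|_2^2.$$
The spectrum of $\xi_jS_jH$ lies in $\{2^{j-1}\leq|k|\leq2^{j+2}\}$, and $S_j=S_jS_n$ for $j<n$. By \eqref{EqSquare} and the maximal inequality,
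$$\|T_2H\|_{H^{-1}}^2\lesssim\int\sum_{j<n}4^{-j}\xi_j^2\,|S_jH|^2\lesssim n\int\sup_{j<n}|S_jS_nH|^2\lesssim n\|S_nH\|_2^2.$$
For the last claim, integrate by parts:
$$\|\varphi\nabla X_{<n}\|_2^2=\langle\xi_{<n}X_{<n}\varphi,\varphi\rangle-2\int X_{<n}\varphi\,\nabla X_{<n}\cdot\nabla\varphi.$$
Apply the splitting to $H=X_{<n}\varphi$, and recall that $\|X_{<n}\|_\infty\lesssim1$. The right hand side is at most a constant times
$$\sqrt n\,\|\varphi\|_2\big(\|\varphi\nabla X_{<n}\|_2+\|\varphi\|_{H^1}\big)+\|\varphi\nabla X_{<n}\|_2\|\nabla\varphi\|_2,$$
and Young's inequality concludes the proof.
\end{proof}

For $\lambda\geq1$, set $|\varphi|_\lambda^2:=\|\nabla\varphi\|_2^2+\lambda\|\varphi\|_2^2$. The dual norm satisfies $|z|_{-\lambda}\leq\|z\|_{H^{-1}}\leq\sqrt\lambda\,|z|_{-\lambda}$. For $I=[s,t]\subset(0,T]$ and $B\subset\TT$, set
$$\tn{\varphi}:=\sup_I|\varphi|_\lambda+\|\partial_t\varphi\|_{L^2(I\times\TT)},\qquad\mu_B(I):=\int_I\big(\|\partial_tu\|_{L^2(B)}+\|\partial_t\bar u\|_{L^2(B)}\big).$$

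\begin{lem}\label{LemKey}
Let $\lambda\geq n$ and $|I|\leq1/\lambda$. If $\varphi,U\in\mcH(I)$ and $\varphi$ vanishes outside $I\times B$, then
$$\Big|\iint_IV\varphi\,\partial_tU\Big|\lesssim\Big(\sqrt{n/\lambda}+n\,\mu_B(I)\Big)\tn{\varphi}\,\tn{U}.$$
\end{lem}

\begin{proof}
We may assume that $\tn\varphi=\tn U=1$. Then $\iint_I\varphi^2\leq\lambda^{-2}$, so the part of $V$ containing $c_n$ contributes $O(n/\lambda)$. With $H:=h\varphi$, the other part equals
\begin{equation}\label{EqThree}
\iint_I(T_1H)\,\partial_tU+\big[\langle T_2H,U\rangle\big]_s^t-\int_I\langle T_2\partial_tH,U\rangle.
\end{equation}
We have $|h|\lesssim1$ and $|\nabla h|\lesssim|\nabla v_n|+|\nabla\bar v_n|$. By \eqref{EqVn}, Lemma \ref{LemCac} and the last claim of Lemma \ref{LemSplit},
$$\iint_I|\nabla H|^2\lesssim\sup_I\|\varphi\|_2^2+\iint_I\big(|\varphi\,\partial_t\varphi|+|\nabla\varphi|^2+n\varphi^2\big)\lesssim\frac1\lambda.$$
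Also $\sup_I\|H\|_2\lesssim\lambda^{-1/2}$. So the first two terms of \eqref{EqThree} are $O(\sqrt{n/\lambda})$.

The third term is $O\big(\sqrt n\int_I\|S_n\partial_tH\|_2\big)$, where $\partial_tH=h\,\partial_t\varphi+\varphi\,\partial_th$. We have $\int_I\|h\,\partial_t\varphi\|_2\lesssim\lambda^{-1/2}$. In dimension $2$, the inequality $\|\varphi\|_m\lesssim\sqrt m\,\|\varphi\|_{H^1}$ holds uniformly in $m\geq2$. With $m=n+1$, the inequalities of Bernstein and H\"older give
$$\|S_n(\varphi\,\partial_th)\|_2\lesssim2^{2n/m}\|\varphi\|_m\|\partial_th\|_{L^2(B)}\lesssim\sqrt n\,\|\partial_th\|_{L^2(B)}.$$
It remains to note that $|\partial_th|\lesssim|\partial_tu|+|\partial_t\bar u|$.
\end{proof}

The next lemma is used with $r=1$ away from time $0$. Small values of $r$ serve to handle initial conditions that are only bounded.

\begin{lem}\label{LemStep}
There is a constant $C_0\geq1$ with the following property. Let $0<r\leq1$ and $\lambda\geq C_0(n+r^{-2})$. Assume that $I=[s,t]\subset(0,T]$ satisfies $|I|\leq1/\lambda$ and $n\sup_x\mu_{B(x,r)}(I)\leq1/C_0$. Then
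$$|z(t)|_{-\lambda}\leq C_0\,r^{-3}\big(|z(s)|_{-\lambda}+2^{-n/12}\big).$$
\end{lem}

\begin{proof}
Let $W(\tau):=\int_s^\tau w$. Let $\mathcal M$ be the supremum over $x$ of the norm $\tn W$ with all spatial integrals restricted to $B(x,r/2)$. It is finite because $w\in\mcH(I)$.

Fix $x\in\TT$ and $\sigma\in I$. Let $\chi$ be a smooth cut-off function, equal to $1$ on $B(x,r/2)$ and supported in $B(x,r)$, with $|\nabla^i\chi|\lesssim r^{-i}$ for $i\leq2$. Put $U:=W(\sigma)-W$, so that $\partial_tU=-w$. Since $\lambda\geq r^{-2}$, we have $\tn{\chi U}+\tn{\chi^2U}\lesssim\mathcal M$. By \eqref{EqVn}, we also have $\|\chi^2U\|_{\mcH(I)}\lesssim n^{3/2}$.

Apply \eqref{EqDiff} on $[s,\sigma]$ with $\varphi=\chi^2U$. After an integration by parts, this gives
\begin{multline*}
\iint_{[s,\sigma]}\chi^2zw+\frac12\int\chi^2|\nabla W(\sigma)|^2=\big\langle z(s),\chi^2W(\sigma)\big\rangle+\iint_{[s,\sigma]}w\operatorname{div}\big(U\nabla\chi^2\big)\\
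-\iint_{[s,\sigma]}V\chi U\,\partial_t(\chi U)+O(2^{-n/6}).
\end{multline*}
The first term on the right is $O(|z(s)|_{-\lambda}\mathcal M)$. The second is bounded by a constant times
$$|I|^{1/2}\big(r^{-1}+r^{-2}\lambda^{-1/2}\big)\mathcal M^2\lesssim C_0^{-1/2}\mathcal M^2.$$
The third is $O(C_0^{-1/2}\mathcal M^2)$ by Lemma \ref{LemKey}. On the left we use \eqref{EqMono}, together with $\lambda\|\chi W(\sigma)\|_2^2\leq\iint_{[s,\sigma]}\chi^2w^2$. Taking the supremum over $x$ and $\sigma$, we find
$$\mathcal M^2\lesssim|z(s)|_{-\lambda}\mathcal M+C_0^{-1/2}\mathcal M^2+2^{-n/6},$$
with a constant independent of $C_0$. For $C_0$ large, it follows that $\mathcal M\lesssim|z(s)|_{-\lambda}+2^{-n/12}$.

Now apply \eqref{EqDiff} on $I$ with the time-independent function $\varphi:=(\lambda-\Delta)^{-1}z(t)$. It satisfies $\tn\varphi=|z(t)|_{-\lambda}$ and $\|\varphi\|_{\mcH(I)}\lesssim1$, so
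$$|z(t)|_{-\lambda}^2=\langle z(s),\varphi\rangle-\int\nabla W(t)\cdot\nabla\varphi+\iint_IV\varphi\,\partial_tW+O(2^{-n/5}).$$
A covering of the torus gives $\tn W\lesssim\mathcal M/r$ and $n\mu_{\TT}(I)\lesssim r^{-2}$. By Lemma \ref{LemKey},
$$|z(t)|_{-\lambda}^2\lesssim\big(|z(s)|_{-\lambda}+r^{-3}\mathcal M\big)|z(t)|_{-\lambda}+2^{-n/5}.$$
The lemma follows after enlarging $C_0$.
\end{proof}

\begin{thm}\label{ThmStab}
Let $0<\theta<1$. If $\|z(0)\|_{H^{-1}}+\ep+\bar\ep\leq\delta\leq1$, then
$$\sup_{t\leq T}\|z(t)\|_{H^{-1}}\lesssim\exp\big(-|\log\delta|^\theta\big).$$
In particular, an energy solution is determined by its parameter and its initial value.
\end{thm}

\begin{proof}
Set $D(t):=\|z(t)\|_{H^{-1}}+(\ep+\bar\ep)^{1/48}$ and $\nu(s,t):=t-s+\mu_{\TT}([s,t])$. Let $0<\eta\leq\eta_0$, where $\eta_0$ is a small constant, and let $n=n(\eta)$ be the largest integer with $\eta\leq2^{-n/12}$. If $D\leq\eta$ at some time, then $\ep,\bar\ep\leq2^{-4n}$ and the preceding lemmas apply.

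\smallskip
\emph{Positive times.} We claim that there is a constant $\nu_0>0$ such that, for $0<s<t\leq T$,
\begin{equation}\label{EqRoot}
D(s)\leq\eta\quad\text{and}\quad\nu(s,t)\leq\nu_0\quad\Longrightarrow\quad D(t)\leq\eta^{1/2}.
\end{equation}
Take $r=1$ and $\lambda=2C_0n$. Cut $[s,t]$ into at most $1+\lambda\nu_0$ intervals on each of which $\nu\leq1/\lambda$. Iterating Lemma \ref{LemStep} gives
$$\|z(t)\|_{H^{-1}}\leq3\sqrt\lambda\,(2C_0)^{1+\lambda\nu_0}\,\eta.$$
Choose $\nu_0$ with $(2C_0)^{2C_0\nu_0}\leq2^{1/48}$. The right hand side is then $O(\sqrt n\,\eta^{3/4})$, and \eqref{EqRoot} follows if $\eta_0$ is small.

\smallskip
\emph{Initial layer.} Assume that $D(0)\leq\eta$. For $t\leq4^{-n}$, take $\varphi=(1-\Delta)^{-1}(z(t)-z(0))$ in \eqref{EqDiff} and let $s\downarrow0$. By \eqref{EqSizes} and \eqref{EqVn},
$$\|z(t)-z(0)\|_{H^{-1}}^2\lesssim\sqrt t\,n^{3/2}+t\sqrt n\,2^n+2^{-n/5}\lesssim\eta^2.$$
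For $4^{-n}<t\leq n^{-5}$, use Lemma \ref{LemStep} once, with $I=[4^{-n},t]$, $r=n^{-2}$ and $\lambda=n^5$. Its hypotheses hold for large $n$, since \eqref{EqCarl} gives $n\mu_{B(x,r)}(I)\lesssim n^{-1/2}$. We obtain $D(t)\lesssim n^9\eta$. Hence $D\leq\eta^{1/2}$ on $[0,n^{-5}]$ if $\eta_0$ is small.

\smallskip
\emph{Conclusion.} By \eqref{EqCarl}, we have $\nu(n^{-5},T)\lesssim\sqrt{\log n}$. So $O(\sqrt{\log n})$ applications of \eqref{EqRoot} cover the rest of $[0,T]$, and
$$\sup_{[0,T]}D\leq\exp\Big(-|\log\eta|\;2^{-C\sqrt{\log n}}\Big).$$
As $n\simeq|\log\eta|$, the right hand side is $\exp(-|\log\eta|^{1-o(1)})$. In particular it is below $\eta_0$ when $\eta$ is small, which justifies each application of \eqref{EqRoot}. Taking $\eta=2\delta^{1/48}$ proves the estimate for small $\delta$. For the other values of $\delta$, it follows from the boundedness of $z$.
\end{proof}

\subsection{Renormalisation}

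\begin{proof}[Proof of Theorem \ref{ThmMain}]
By Proposition \ref{PropApriori} and Theorem \ref{ThmStab}, the $\rho^\ep$ converge in $C([0,T],H^{-1})$ to a bounded function $\rho$. The $u^\ep$ are equicontinuous for positive times. As in Step 5 above, each of their limit points equals $u:=b(\rho)$. So $u^\ep\to u$ uniformly on $[s,T]\times\TT$. By weak compactness, $v:=\Phi(-X,u)$ belongs to $\mcH(I)$ for $I\subset(0,T]$, and $[u]\lesssim1$.

We now check \eqref{EqWeak} for $\ep=0$. The derivatives of $v^\ep$ are only known to converge weakly, so we use the freedom in the choice of $n$. Fix $I$, $\varphi\in\mcH(I)$ and $n\geq1$, and put $\varphi_n:=p(X_{<n},v)\varphi$. Write \eqref{EqWeak} for $\rho^\ep$ with the test function $p(Y^\ep_n,v^\ep_n)\varphi_n$, using \eqref{EqForm} at level $n$.

As $\ep\downarrow0$, we have $v^\ep_n\to v_n$ uniformly and weakly in $H^1(I\times\TT)$. By Lemmas \ref{LemNoise} and \ref{LemPair}, every term converges to its counterpart for $\ep=0$, except possibly
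$$\iint_I\rho^\ep\,\partial_vp\;\partial_tv^\ep_n\,\varphi_n\qquad\text{and}\qquad\iint_Iq\,|\nabla v^\ep_n|^2\varphi_n.$$
These two terms, and their counterparts, are bounded by $C_{I,\varphi}\,n^3\|Y_n\|_\infty$. So the left hand side of \eqref{EqWeak}, for $\ep=0$ and $\psi=p(X,v)\varphi$, is $O(2^{-n/2})$. It does not depend on $n$ by Lemma \ref{LemForm}, hence it vanishes.

Thus $\rho$ is an energy solution of \eqref{EqLimit}, of size $\lesssim1$. Theorem \ref{ThmStab} gives its uniqueness and the estimate \eqref{EqStab}. Point (3) follows by interpolation between the uniform convergence and the H\"older bounds of Proposition \ref{PropApriori}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorMain}]
The growth assumption means that $1/a(u)\gtrsim(1+|f(u)|)/(1+|u|)$. So $A$ is an increasing homeomorphism of $\RR$, and $(A^{-1},f)$ satisfies (A). Apply Theorem \ref{ThmMain} with $\rho_0=A(u_0)$. Under the hypotheses of \cite{BDH}, their theorem gives convergence in $\mcC^\alpha$ to the paracontrolled solution on some interval $[0,T_0]$. Point (3) gives convergence in $\mcC^\alpha$ on $[T_0/2,T]$.
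\end{proof}

\appendix
\section{Side results}

\begin{proof}[Proof of Lemma \ref{LemNoise}]
Let $Z_n:=\sum_{j<n}4^{-j}\xi_j^2$. For fixed $x$, the variables $2^{-j}\xi_j(x)$ are independent centred Gaussians with bounded variances. So $\EE e^{cZ_n(x)}\leq2^n$ for some $c>0$. The function $Z_n$ is a nonnegative trigonometric polynomial of degree at most $2^{n+1}$. By Bernstein's inequality, it exceeds half its maximum on a disc of radius comparable to $2^{-n}$. Hence
$$\EE e^{c\|Z_n\|_\infty/2}\leq C4^n\,\EE\int e^{cZ_n}\leq C8^n,$$
and \eqref{EqSquare} follows from the Borel--Cantelli lemma.

Let $\Xi^\ep$ be $\zeta^\ep_n$ or $\widehat\zeta^\ep_n$. This is a stationary field in the second Wiener chaos. In terms of the Fourier coefficients $\xi(k)$ of the noise, its coefficient of index $m$ is
$$\sum_{\substack{k+l=m\\0<|l|\leq|k|,\ |k|\geq2^n}}\sigma(k,l)\,e^{-\ep(|k|^2+|l|^2)}\,{:}\,\xi(k)\xi(l)\,{:}\,,\qquad|\sigma(k,l)|\leq\frac C{|k||l|}.$$
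In this sum $|k|\geq|l|\vee(N/2)$, where $N:=2^n\vee|m|$. For small $\theta>0$, the increment of the coefficient between $\ep$ and $\ep'$ therefore has variance at most
$$C|\ep-\ep'|^{2\theta}\sum_{l\neq0}(N\vee|l|)^{4\theta-2}|l|^{-2}\leq C|\ep-\ep'|^{2\theta}N^{5\theta-2}.$$
Choose $\kappa'\in(\delta,\kappa)$, and $\theta$ such that $\delta':=\kappa'-\frac52\theta>\delta$. The Littlewood--Paley blocks then satisfy
$$\EE\big|\Delta_i(\Xi^\ep-\Xi^{\ep'})(x)\big|^2\leq C|\ep-\ep'|^{2\theta}\,4^{\kappa'i}\,4^{-\delta'n}.$$
The same bound holds for $\Delta_i\Xi^\ep$, without the factor $|\ep-\ep'|^{2\theta}$. Gaussian hypercontractivity, the Besov embedding and Kolmogorov's criterion give the continuous extension to $[0,1]$, together with $\EE\sup_\ep\|\Xi^\ep\|_{C^{-\kappa}}\leq C2^{-\delta'n}$. Multiplying by $2^{\delta n}$ and summing over $n$ gives the almost sure bound. It suffices to do this for rational $\delta$ and $\kappa$.
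\end{proof}

\begin{proof}[Proof of Lemma \ref{LemPair}]
Write $K:=F(Y,v)\varphi$. Then $\|K\|_1\leq\|\omega\|_1$. Changing the two arguments of $H$ one at a time, we get for every $h\in\RR^2$ and almost every $x$,
$$|K(x+h)-K(x)|\lesssim\|Y\|_{C^{1/2}}|h|^{1/2}\omega(x+h)+\frac{|h|}r\int_0^1\omega(x+\sigma h)\,d\sigma.$$
Hence $\|K(\cdot+h)-K\|_1\lesssim(|h|/r)^{2\kappa}\|\omega\|_1$ for $|h|\leq r$, and this bound is trivial for $|h|>r$. This is the first estimate. The second follows from the embedding $B^{2\kappa}_{1,\infty}\subset B^\kappa_{1,1}$ and the duality between $B^\kappa_{1,1}$ and $C^{-\kappa}$.
\end{proof}

\end{document}
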